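\documentclass[a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,mathrsfs,mathtools,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\C{\mathbb{C}} \def\N{\mathbb{N}} \def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}}
\def\P{\mathbb{P}} \def\A{\mathbb{A}} \def\F{\mathbb{F}}
\def\B{\mathscr{B}} \def\sA{\mathscr{A}} \def\sS{\mathscr{S}} \def\sI{\mathscr{I}}
\let\leq\leqslant \let\geq\geqslant
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{THM}{Main Theorem}

\title{On the instability of complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A well-known question in the model theory of fields asks whether the field \(\C(t)\) is stable. We prove that it is not, and that neither is the function field of any curve over an algebraically closed field of characteristic zero. Such a field has the strict order property, interprets Presburger arithmetic, and has infinite burden. The proof rests on a first-order formula which says that all maps from a curve to an abelian variety lift along a given isogeny. With this formula we define the geodesics in the \(\ell\)-adic building attached to an isogeny class of abelian surfaces.
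\end{abstract}

\maketitle

\section{Introduction}

A field \(K\) is \emph{unstable} if there is a definable set \(D\subset K^m\times K^{m'}\) with the \emph{order property}: for every \(r\), there are \(a_0,\dots,a_r\in K^m\) and \(b_0,\dots,b_r\in K^{m'}\) such that \((a_i,b_j)\in D\) exactly when \(i\geq j\). Otherwise \(K\) is \emph{stable}. Separably closed fields are stable, and the problem of finding all stable fields goes back to the 1970s. Its best known test case is the following question: \emph{is the field \(\C(t)\) stable?}

Several classes of fields are known to contain no unexpected stable member. Macintyre \cite{Mac71} proved that an infinite \(\omega\)-stable field is algebraically closed, and Cherlin and Shelah \cite{C-S80} extended this to superstable fields. Duret \cite{Dur80} proved that a stable pseudo-algebraically closed field is separably closed, and Johnson, Tran, Walsberg and Ye \cite{JTWY24} reached the same conclusion for all large fields. These results do not decide the case of \(\C(t)\), which is not large. In the opposite direction, a new stable field is constructed in the recent preprint \cite{New26}, using the geometric Lang conjecture.

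Many function fields are unstable because they interpret arithmetic. This is so for \(\mathbb{R}(t)\) \cite{Rob64,Den78}, for function fields of complex varieties of dimension at least two \cite{K-R92,Eis04}, and for function fields of curves in odd characteristic \cite{E-S09}. For complex curves no such interpretation is known. The usual definitions of valuations by quadratic forms break down because of Tsen's theorem, and the decidability of the theory of \(\C(t)\) is an old open problem.

The known source of complicated definable sets in \(\C(t)\) is the twisted elliptic curve used by Denef \cite{Den78}, whose rational points are maps between elliptic curves. It allows one to define the set of singular moduli and the relation of isogeny. The work closest to ours is that of Scanlon \cite{Sca25}, who studied these sets and proved that the complex field with a predicate for the singular moduli is nevertheless stable and decidable.\\

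In this paper we answer the above question, for every curve.

\begin{THM}
Let \(K\) be the function field of a curve over an algebraically closed field of characteristic zero. Then \(K\) is unstable. More precisely, the following hold in the language of rings.
\begin{enumerate}
\item The field \(K\) has the strict order property, and it interprets Presburger arithmetic \((\N,+)\).
\item For each prime \(\ell\), the rings \(\Z/\ell^n\Z\) are interpretable in \(K\) uniformly in \(n\geq1\).
\item The theory of \(K\) is not strong. In particular, \(K\) has infinite burden and infinite dp-rank.
\end{enumerate}
\end{THM}

The strict order property means that some definable preorder has arbitrarily long strict chains. It implies that the theory of \(K\) is not simple. In (2), the formulas are independent of \(n\) and only their parameters vary. For the notions in (3) we refer to \cite{Adl07,Che14}; the combinatorial statement which we prove is \eqref{eq:pattern} below.

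We do not prove that \(K\) is undecidable, nor that it has the independence property. The structure which we extract from \(K\) at a prime \(\ell\) is also interpretable in \(\Q_\ell\), which has neither of these properties.

The main idea is to record not only whether there is a non-constant map from a curve to an abelian variety, but also the \'etale covers to which all such maps lift. For \(\C(t)\), this already gives the order property for one Diophantine equation, namely
\begin{equation}\label{eq:quartic}
(t-1)(t-\lambda)\,y^2=(tx^2-1)(tx^2-\mu),\qquad \lambda,\mu\in\C.
\end{equation}
The argument is short enough to be given here in full.

Take \(\tau\) in the upper half plane, not quadratic over \(\Q\). For \(i\in\N\), set \(\Gamma_i=\Z+2^i\tau\Z\) and \(E_i=\C/\Gamma_i\), and define \(\chi_i\colon\Gamma_i\to\Z/2\Z\) by \(\chi_i(a+2^i\tau b)=a\bmod 2\). Choose an equation \(s^2=t(t-1)(t-\lambda_i)\) for \(E_i\) in which the \'etale double cover given by \(\chi_i\) is obtained by adjoining \(\sqrt t\). We claim that
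\[
\text{\eqref{eq:quartic} with }(\lambda,\mu)=(\lambda_i,\lambda_j)\text{ has a solution in }\C(t)\quad\Longleftrightarrow\quad i\geq j.
\]
A solution has \(x\neq0\), and \((t,s)\mapsto(tx^2,sxy)\) is then a morphism \(E_i\to E_j\) which pulls \(\chi_j\) back to \(\chi_i\). If \(i<j\), every morphism \(E_i\to E_j\) is, up to translation, induced by multiplication by an integer divisible by \(2^{j-i}\). It pulls \(\chi_j\) back to zero, so there is no solution. If \(i\geq j\), the natural isogeny \(E_i\to E_j\) pulls \(\chi_j\) back to \(\chi_i\). Write it as \((t,s)\mapsto(R(t),sR_1(t))\), where \(R\) has a simple pole at infinity. Then \(R/t\) is a square in \(\C(t,s)\), so it is either a square in \(\C(t)\) or \(t(t-1)(t-\lambda_i)\) times such a square. Its order at infinity rules out the second case. Hence \(R=tx^2\) with \(x\in\C(t)\), and \((x,R_1/x)\) is a solution.

The curves \(E_i\) lie along a ray in the tree of \(2\)-isogenies, and what \eqref{eq:quartic} detects is the direction in which \(E_i\) is seen from \(E_j\), however far apart they are. To obtain addition, one must also compare distances. We therefore replace elliptic curves by abelian surfaces. The tree becomes a two-dimensional building, which contains rectangles, and opposite sides of a rectangle have the same length. To pass from \(\C(t)\) to an arbitrary curve, we choose twists which acquire no additional points over \(K\). The idea of finding such twists with Noot's specialization theorem \cite{Noo95} is due to Moret-Bailly \cite{MB05}, who used it for elliptic curves.

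The paper is organized as follows. Section \ref{se:lattices} contains only \(\ell\)-adic linear algebra. We introduce a metric space of symplectic lattices and study what can be defined from its betweenness relation. In Section \ref{se:proof} we map an isogeny class of Jacobians of genus two onto this space, and we prove that betweenness becomes definable in \(K\).\\

Throughout, \emph{definable} and \emph{interpretable} allow parameters, and \(0\in\N\). We write \(T_\ell B\) for the Tate module of an abelian variety \(B\), and we fix an isomorphism \(\Z_\ell(1)\cong\Z_\ell\). Standard facts on abelian varieties can be found in \cite{Mum70}.

\section{Betweenness for symplectic lattices}\label{se:lattices}

In this section we fix a prime \(\ell\) and a four-dimensional \(\Q_\ell\)-vector space \(V\) with a symplectic form \(\omega\). The space considered below is the set of hyperspecial vertices of the Bruhat--Tits building of \(\mathrm{Sp}(V)\), see \cite{Gar97}. We work directly with lattices.

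\subsection{The space of lattices}

A \(\Z_\ell\)-lattice \(L\subset V\) is called \emph{symplectic} if there is an integer \(\nu(L)\) such that \(\omega_L=\ell^{-\nu(L)}\omega\) is a perfect pairing \(L\times L\to\Z_\ell\). Let \(\B_\ell\) be the set of homothety classes of symplectic lattices. We often use the same letter for a lattice and for its class.

For symplectic lattices \(L\) and \(M\), let \(v(L,M)\) be the least valuation of an element of \(\omega(L,M)\), and let \(a(L,M)\) be the least integer \(a\) such that \(\ell^aL\subset M\). Since \(M\) is self-dual for \(\omega_M\), one has \(a(L,M)=\nu(M)-v(L,M)\). Set
\begin{equation}\label{eq:distance}
d(L,M)=a(L,M)+a(M,L)=\nu(L)+\nu(M)-2v(L,M).
\end{equation}
The first expression shows that \(d\) is a distance on \(\B_\ell\). For \(P,Q\in\B_\ell\), write
\[
[P,Q]=\{R\in\B_\ell\mid d(P,R)+d(R,Q)=d(P,Q)\}.
\]
We regard \(\B_\ell\) as a first-order structure whose only relation is the ternary \emph{betweenness relation} \(R\in[P,Q]\). In the rest of this section, definability refers to this structure.

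We say that \(L\) is \emph{primitive in} \(M\) if \(L\subset M\) and \(L\not\subset\ell M\). Every class has exactly one representative which is primitive in \(M\). Its image in the symplectic \(\F_\ell\)-vector space \(M/\ell M\) is denoted by \(\overline L\). Similarly, a vector of \(M\) is primitive if it does not lie in \(\ell M\).

\begin{lemma}\label{lem:between}
Let \(L\) and \(N\) be symplectic lattices which are primitive in a symplectic lattice \(M\).
\begin{enumerate}
\item If \(L\neq M\), then \(\overline L\) is isotropic.
\item One has \(N\in[M,L]\) if and only if \(L\subset N\).
\item One has \(M\in[L,N]\) if and only if no Lagrangian subspace of \(M/\ell M\) contains both \(\overline L\) and \(\overline N\).
\end{enumerate}
\end{lemma}

\begin{proof}
Primitivity gives \(v(L,M)=\nu(M)\), hence \(d(M,L)=\nu(L)-\nu(M)\), and likewise for \(N\). If \(L\neq M\), then \(v(L,L)=\nu(L)>\nu(M)\), which proves (1). From \eqref{eq:distance} we get
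\begin{align*}
d(M,N)+d(N,L)-d(M,L)&=2a(L,N),\\
d(L,M)+d(M,N)-d(L,N)&=2\big(v(L,N)-\nu(M)\big).
\end{align*}
Both quantities are non-negative. The first vanishes exactly when \(L\subset N\), which proves (2). The second is positive exactly when \(\overline L\) and \(\overline N\) are orthogonal. If \(L\) and \(N\) are both different from \(M\), this means by (1) that \(\overline L+\overline N\) is isotropic, that is, contained in a Lagrangian subspace. If one of them equals \(M\), both conditions in (3) hold.
\end{proof}

\subsection{Special vertices}

Let \(O\) be a symplectic lattice, and let \((e_1,e_2,e_1^*,e_2^*)\) be a symplectic basis of \(O\). This means that \(\omega_O(e_i,e_j^*)=\delta_{ij}\) and \(\omega_O(e_1,e_2)=\omega_O(e_1^*,e_2^*)=0\). For \(m,n\in\N\), set
\[
L_{m,n}=\langle e_1,\ \ell^ne_2,\ \ell^{m+n}e_1^*,\ \ell^me_2^*\rangle.
\]
This is a symplectic lattice, primitive in \(O=L_{0,0}\). One has
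\[
\nu(L_{m,n})=\nu(O)+m+n,\qquad v(L_{m,n},L_{m',n'})=\nu(O)+\min(m,m')+\min(n,n'),
\]
and therefore
\begin{equation}\label{eq:flat}
d(L_{m,n},L_{m',n'})=|m-m'|+|n-n'|.
\end{equation}
By the symplectic elementary divisor theorem, every symplectic lattice which is primitive in \(O\) equals \(L_{m,n}\) for some symplectic basis of \(O\) and some \(m\geq n\geq0\).

By a \emph{Lagrangian} of \(O\) we mean an isotropic direct summand of rank two. An element of \(\B_\ell\) is called \emph{special with respect to} \(O\) if it is the class of \(\Lambda+\ell^nO\) for a Lagrangian \(\Lambda\) of \(O\) and some \(n\in\N\). Its distance from \(O\) is then \(n\). For instance,
\[
L_{n,0}=\langle e_1,e_2\rangle+\ell^nO\qquad\text{and}\qquad L_{0,n}=\langle e_1,e_2^*\rangle+\ell^nO
\]
are special with respect to \(O\).

\begin{lemma}\label{lem:special}
The set of pairs \((O,Q)\) such that \(Q\) is special with respect to \(O\) is definable.
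\end{lemma}

\begin{proof}
We show that \(Q\) is not special if and only if there are \(R,R'\in[O,Q]\setminus\{O\}\) with \(O\in[R,R']\). If \(Q\) is not special, then \(Q=L_{m,n}\) in some basis, with \(m\geq n\geq1\). By \eqref{eq:flat} we can take \(R=L_{1,0}\) and \(R'=L_{0,1}\).

Suppose that \(Q=\Lambda+\ell^nO\), and let \(R\in[O,Q]\setminus\{O\}\) be represented by a lattice primitive in \(O\). By Lemma \ref{lem:between}, \(\overline R\) is isotropic and contains the image \(\overline\Lambda\) of \(\Lambda\). Thus \(\overline R=\overline\Lambda\). By part (3) of the same lemma, \(O\) does not lie between two such elements.
\end{proof}

\subsection{Rectangles}

We call \((P,Q,S,R)\in\B_\ell^4\) a \emph{rectangle} if \(Q,R\in[P,S]\) and \(P,S\in[Q,R]\). This is a definable condition, and it gives
\begin{align*}
d(P,Q)+d(Q,S)&=d(P,R)+d(R,S),\\
d(P,Q)+d(P,R)&=d(Q,S)+d(R,S).
\end{align*}
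Adding and subtracting, we find that in every rectangle
\begin{equation}\label{eq:sides}
d(P,Q)=d(R,S)\qquad\text{and}\qquad d(Q,S)=d(P,R).
\end{equation}
By \eqref{eq:flat}, \((L_{0,0},L_{m,0},L_{m,n},L_{0,n})\) is a rectangle for all \(m,n\in\N\).

\begin{lemma}\label{lem:equidistance}
There is a definable ternary relation \(\Eq\) such that \(\Eq(O;Q,Q')\) implies \(d(O,Q)=d(O,Q')\), and such that the converse holds when \(Q\) and \(Q'\) are special with respect to \(O\).
\end{lemma}

\begin{proof}
Write \(Q\sim_OQ'\) if there are \(R,S\) such that both \((O,Q,S,R)\) and \((O,Q',S,R)\) are rectangles. This relation is symmetric, and by \eqref{eq:sides} it implies \(d(O,Q)=d(O,Q')\). Let \(\Eq(O;Q,Q')\) say that there are \(Q_1,Q_2,Q_3\) with
\[
Q\sim_OQ_1\sim_OQ_2\sim_OQ_3\sim_OQ'.
\]
It remains to prove the converse. Fix \(n\), and write \(Q_\Lambda=\Lambda+\ell^nO\) for a Lagrangian \(\Lambda\) of \(O\).

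Let \((e_1,e_2,e_1^*,e_2^*)\) be a symplectic basis of \(O\). The two symplectic bases
\[
(e_1,\ e_2,\ e_1^*,\ e_2+e_2^*)\qquad\text{and}\qquad(e_1,\ e_2^*,\ e_1^*,\ -e_2-e_2^*)
\]
give the same lattice \(L_{0,n}\) and the same lattice \(L_{n,n}\). The two lattices \(L_{n,0}\) which they give are therefore related:
\begin{equation}\label{eq:step}
Q_{\langle e_1,e_2\rangle}\sim_OQ_{\langle e_1,e_2^*\rangle}.
\end{equation}
Applying \eqref{eq:step} to the symplectic basis \((e_2^*,e_1,-e_2,e_1^*)\), we also get \(Q_{\langle e_1,e_2^*\rangle}\sim_OQ_{\langle e_1^*,e_2^*\rangle}\). Any two complementary Lagrangians can be written as \(\langle e_1,e_2\rangle\) and \(\langle e_1^*,e_2^*\rangle\), so the corresponding vertices are joined in two steps.

Finally, any two Lagrangians of \(O\) have a common Lagrangian complement. Indeed, \(O/\ell O\) has \(\ell^3+\ell^2+\ell+1<2\ell^3\) Lagrangian subspaces, and \(\ell^3\) of them are complementary to a given one. So there is a common complement modulo \(\ell\), and it lifts to a Lagrangian of \(O\). Hence four steps always suffice.
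\end{proof}

\subsection{Interpretations}

We can now prove the properties of \(\B_\ell\) which will be transferred to function fields.

\begin{proposition}\label{prop:building}
The structure \(\B_\ell\) has the following properties.
\begin{enumerate}
\item It has a definable partial order with an infinite chain, and it interprets \((\N,+)\).
\item It interprets the rings \(\Z/\ell^n\Z\) uniformly in \(n\geq1\).
\item It has a uniformly definable family \((\Omega_{\ell,j})_{j\in\N}\) of non-empty, pairwise disjoint subsets.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a symplectic lattice \(O\) with a symplectic basis, and represent all classes by lattices primitive in \(O\). Let \(\Sigma\) be the set of vertices which are special with respect to \(O\). It is definable by Lemma \ref{lem:special}.

(1) By Lemma \ref{lem:between}, the relation \(Q\in[O,Q']\) is the partial order \(Q\supset Q'\). The lattices \(L_{n,0}\) form an infinite chain.

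The map \(\delta\colon\Sigma\to\N\) given by \(\delta(Q)=d(O,Q)\) is surjective, and the relation \(\delta(Q)=\delta(Q')\) is definable by Lemma \ref{lem:equidistance}. We claim that \(m+n=r\) if and only if there are \(Q,R,Q'\in\Sigma\) and \(S\in\B_\ell\) such that \(\delta(Q)=m\), \(\delta(R)=n\), \(\delta(Q')=r\), and
\[
(O,Q,S,R)\text{ is a rectangle},\qquad Q\in[O,Q'],\qquad\Eq(Q;S,Q').
\]
These conditions imply \(r=m+d(Q,Q')=m+d(Q,S)=m+n\), by \eqref{eq:sides}. Conversely, take
\[
Q=L_{m,0},\qquad R=L_{0,n},\qquad S=L_{m,n},\qquad Q'=L_{m+n,0}.
\]
In the symplectic basis \((e_1,e_2,\ell^me_1^*,\ell^me_2^*)\) of \(Q\), the lattices \(S\) and \(Q'\) become \(L_{0,n}\) and \(L_{n,0}\). They are thus special with respect to \(Q\) and at the same distance from it, so \(\Eq(Q;S,Q')\) holds. This proves the claim, and \(\delta\) is an interpretation of \((\N,+)\).

(2) Set \(\Sigma_n=\delta^{-1}(n)\). These sets are uniformly definable, using an element of \(\Sigma_n\) as a parameter. By a \emph{point} we mean the submodule of \(O/\ell^nO\) generated by a primitive vector. The points form the projective space \(\P^3(\Z/\ell^n\Z)\), which we interpret first.

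Say that \(Q_1,\dots,Q_r\in\Sigma_n\) \emph{meet} if they contain a common primitive vector of \(O\). This is equivalent to the definable condition that there is an \(S\) with \(Q_i\in[O,S]\) for all \(i\). Indeed, such an \(S\) is contained in every \(Q_i\) and contains a primitive vector. Conversely, a common primitive vector \(w\) is the first vector of some symplectic basis, and in that basis \(L_{n,n}\subset\langle w\rangle+\ell^nO\subset Q_i\).

Consider the pairs \((Q,Q')\in\Sigma_n^2\) which meet and satisfy \(O\in[Q,Q']\). For such a pair, \((Q\cap Q')/\ell^nO\) is a point. To see this, let \(w\) be a common primitive vector, and complete it to a basis \((w,w_1)\) of \(Q/\ell^nO\). The form \(\omega_O\) vanishes modulo \(\ell^n\) on \(Q'\). By Lemma \ref{lem:between}, \(\overline Q\) and \(\overline{Q'}\) are not orthogonal, so there is \(w'\in Q'\) such that \(\omega_O(w_1,w')\) is a unit. If \(aw_1\in Q'\), pairing with \(w'\) gives \(a\equiv0\bmod\ell^n\), as required.

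Every point is obtained in this way, from the pair \((L_{n,0},L_{0,n})\) in a suitable basis. Two pairs give the same point if and only if their four members meet. The point given by \((Q,Q')\) lies in \(Q''/\ell^nO\) if and only if \(Q,Q',Q''\) meet. Congruence of points modulo \(\ell\) is definable as well, because \(Q+\ell O\) is the unique element of \(\Sigma_1\cap[O,Q]\).

Two points are orthogonal for \(\omega_O\) modulo \(\ell^n\) if and only if they lie in a common element of \(\Sigma_n\). Only necessity needs a proof. Choose a symplectic basis in which the first point is generated by \(e_1\). The second is then generated by \(ae_1+bw\), with \(w\) primitive in \(\langle e_2,e_2^*\rangle\), and both lie in \(\langle e_1,w\rangle+\ell^nO\). Thus orthogonality is definable.

We return to the fixed basis. The points orthogonal to \(e_1\) are generated by vectors \(xe_1+ye_2+ze_2^*\), and those orthogonal to \(e_1^*\) by vectors \(ae_1^*+be_2^*-ce_2\). The pairing of these two vectors is \(ax+by+cz\). We have therefore interpreted the points, the lines and the incidence relation of the projective plane over \(\Z/\ell^n\Z\).

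The ring is recovered by von Staudt's constructions. Write \((x,y)\) for \([x:y:1]\). The points \((x,0)\) are the points of the line \(y=0\) which are not congruent to \([1:0:0]\) modulo \(\ell\), so they form a definable set. Given \((x,0)\) and \((x',0)\), let \(p=[x':-1:0]\) be the point at infinity of the line joining \((0,1)\) and \((x',0)\).
\begin{itemize}
\item The line joining \((x,0)\) and \([0:1:0]\) meets the line \(y=z\) in \((x,1)\). The line joining \((x,1)\) and \(p\) meets the first axis in \((x+x',0)\).
\item The line joining \((x,0)\) and \([1:-1:0]\) meets the second axis in \((0,x)\). The line joining \((0,x)\) and \(p\) meets the first axis in \((xx',0)\).
\end{itemize}
At each step the two points joined, or the two lines intersected, are distinct modulo \(\ell\). The result of each step is therefore unique. None of the formulas used depends on \(n\).

(3) For \(j\in\N\), set
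\[
Q_j=\langle e_1+\ell^je_1^*,\ e_2+\ell^je_2^*\rangle+\ell^{j+1}O\qquad\text{and}\qquad\Omega_{\ell,j}=\{S\in\B_\ell\mid Q_j\in[O,S]\}.
\]
Then \(Q_j\in\Omega_{\ell,j}\). A vector \(\sum_i(x_ie_i+y_ie_i^*)\) of \(O\) lies in \(Q_j\) if and only if \(y_i\equiv\ell^jx_i\bmod\ell^{j+1}\) for \(i=1,2\). If it also lies in \(Q_{j'}\) with \(j'>j\), then \(y_i\equiv0\bmod\ell^{j+1}\), and so \(x_i\equiv0\bmod\ell\). Hence \(Q_j\cap Q_{j'}\subset\ell O\), and \(\Omega_{\ell,j}\cap\Omega_{\ell,j'}\) is empty by Lemma \ref{lem:between}.
\end{proof}

\section{Proof of the main theorem}\label{se:proof}

\subsection{Setting}\label{sse:setting}

Let \(k\) be an algebraically closed field of characteristic zero, let \(X\) be a smooth connected projective curve over \(k\), and let \(K=k(X)\). Let \(\sS\subset\A^6_k\) be the variety of monic squarefree polynomials of degree six. For \(f\in\sS(k)\), denote by \(C_f\) the smooth projective curve of genus two with equation \(y^2=f(u)\), and by \(J_f\) its Jacobian.

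We use the following theorem of Noot \cite[\S1]{Noo95}. It is proved there over finitely generated fields of characteristic zero, and the form below follows by descending the data to such a field.

\begin{theorem}[Noot]\label{thm:Noot}
Let \(U\) be a smooth irreducible \(k\)-variety with geometric generic point \(\bar\eta\), and let \(\sA\to U\) be an abelian scheme. There is \(c\in U(k)\) such that the specialization map \(\End(\sA_{\bar\eta})\to\End(\sA_c)\) is bijective.
\end{theorem}

Applied to the product of \(\sA\) with a constant abelian variety \(B\), the theorem also makes specialization bijective on homomorphisms to and from \(B\).

The geometric generic Jacobian over \(\sS\) has endomorphism ring \(\Z\), see for instance \cite{Zar00}. It is simple and is not defined over \(k\), so it receives no non-zero homomorphism from \(\Jac(X)\). By Theorem \ref{thm:Noot} we can therefore fix a Jacobian \(A\) of a curve of genus two over \(k\) such that
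\begin{equation}\label{eq:choiceA}
\End(A)=\Z\qquad\text{and}\qquad\Hom(\Jac(X),A)=0.
\end{equation}
Set
\[
\sI=\{f\in\sS(k)\mid J_f\text{ is isogenous to }A\}\subset K^6.
\]
For each prime \(\ell\), let \(\B_\ell\) be the space of Section \ref{se:lattices} for \(V=T_\ell A\otimes\Q_\ell\), equipped with the Weil pairing of the principal polarization \(\theta\) of \(A\).

Take \(f\in\sI\) and an isogeny \(\psi\colon J_f\to A\). Since \(\End(J_f)=\Z\), the polarization \(\psi^*\theta\) is a multiple of the principal polarization of \(J_f\). Hence \(\psi(T_\ell J_f)\) is a symplectic lattice. Its class does not depend on \(\psi\), because \(\Hom(J_f,A)\cong\Z\). We obtain a map
\[
\beta_\ell\colon\sI\to\B_\ell,\qquad f\mapsto\psi(T_\ell J_f).
\]
The rest of the paper is devoted to the following statement.

\begin{theorem}\label{thm:definable}
The set \(\sI\) is definable in \(K\). For every prime \(\ell\), the set
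\[
\big\{(f,f',f'')\in\sI^3\ \big|\ \beta_\ell(f)\in[\beta_\ell(f'),\beta_\ell(f'')]\big\}
\]
is definable in \(K\). For distinct primes \(\ell_1,\dots,\ell_r\), the map \((\beta_{\ell_1},\dots,\beta_{\ell_r})\colon\sI\to\B_{\ell_1}\times\cdots\times\B_{\ell_r}\) is surjective.
\end{theorem}

We begin by deducing the Main Theorem from it.

\begin{proof}[Theorem \ref{thm:definable} \(\Rightarrow\) Main Theorem]
The map \(\beta_\ell\) is an interpretation of \(\B_\ell\) in \(K\). Assertions (1) and (2) of the Main Theorem thus follow from the corresponding assertions of Proposition \ref{prop:building}. In particular \(K\) is unstable.

For (3), set \(W_{\ell,j}=\beta_\ell^{-1}(\Omega_{\ell,j})\subset K^6\). For fixed \(\ell\), these sets are uniformly definable and pairwise disjoint. By the surjectivity in Theorem \ref{thm:definable},
\begin{equation}\label{eq:pattern}
W_{\ell_1,j_1}\cap\cdots\cap W_{\ell_r,j_r}\neq\varnothing
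\end{equation}
for all distinct primes \(\ell_1,\dots,\ell_r\) and all \(j_1,\dots,j_r\in\N\). This is an inp-pattern of infinite depth, with one row for each prime. By definition \cite{Adl07}, the theory of \(K\) is then not strong. Burden is sub-multiplicative \cite{Che14}, so it is already infinite in one variable. Finally, the dp-rank is at least the burden.
\end{proof}

\subsection{Quadratic extensions without additional points}

A map from \(C_f\) to an abelian variety \(B\) gives a point of \(B\) over a quadratic extension of \(K\). When \(K\) is not a rational function field, \(B\) may have other points over this extension. We show here that they can be avoided by translating the variable of \(f\).

Using a general projection, fix a non-constant map \(t\colon X\to\P^1\) which is unramified over \(\infty\) and has all its ramification indices at most two. For \(f\in\sS(k)\), the map \(u\colon C_f\to\P^1\) has the same two properties. For \(c\in k\), consider the fibre product
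\[
Y_{f,c}=\{(x,p)\in X\times C_f\mid t(x)=u(p)+c\text{ in }\P^1\},
\]
with its projection \(\pr\colon Y_{f,c}\to C_f\). We call \(c\) \emph{admissible} for \(f\) if \(f(b-c)\neq0\) for every branch point \(b\) of \(t\). This means that \(t\) and \(u+c\) have disjoint branch loci, and it excludes only finitely many values of \(c\).

\begin{lemma}\label{lem:connected}
Let \(c\) be admissible for \(f\). Then \(Y_{f,c}\) is a smooth connected curve with function field
\[
K_{f,c}=K[y]/\big(y^2-f(t-c)\big).
\]
Moreover, for every connected finite \'etale cover \(C'\to C_f\), the curve \(Y_{f,c}\times_{C_f}C'\) is connected.
\end{lemma}

\begin{proof}
The curve \(Y_{f,c}\times_{C_f}C'\) is the fibre product \(X\times_{\P^1}C'\) of two covers with disjoint branch loci, so it is smooth. The Galois closures of these covers also have disjoint branch loci. The intersection of their function fields is thus unramified over \(\P^1\), hence trivial. Therefore \(k(X)\) and \(k(C')\) are linearly disjoint over \(k(\P^1)\), and the fibre product is connected. The first assertion is the case \(C'=C_f\).
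\end{proof}

\begin{proposition}\label{prop:twist}
Let \(B\) be an abelian variety over \(k\) with \(\Hom(\Jac(X),B)=0\), and let \(f\in\sS(k)\). There is an admissible \(c\) such that every morphism \(Y_{f,c}\to B\) factors through \(\pr\colon Y_{f,c}\to C_f\).
\end{proposition}

\begin{proof}
The curves \(Y_{f,c}\) form a flat projective family over the affine line with coordinate \(c\). It is smooth, with connected fibres, over the open set \(U\) of admissible values. It has a section, given by any pair \((x,p)\) with \(t(x)=u(p)=\infty\). A fibre is singular at \((x,p)\) only if \(t\) is ramified at \(x\) and \(u\) is ramified at \(p\). Both ramification indices are then equal to two, so the singularity is a node.

Let \(Y_\eta\) be the generic fibre, let \(J_\eta\) be its Jacobian, and set
\[
G=\Hom(J_{\bar\eta},B_{\bar\eta}).
\]
This is a free \(\Z\)-module of finite rank, on which the absolute Galois group of \(k(c)\) acts through a finite quotient. We claim that this action is trivial. Since all fibres are nodal, the inertia group at every point of \(\A^1(k)\) acts unipotently on \(T_\ell J_{\bar\eta}\) \cite[Expos\'e IX]{SGA7}. The group \(G\) embeds equivariantly in \(\Hom(T_\ell J_{\bar\eta},T_\ell B)\). Each element of inertia therefore acts on \(G\) unipotently and with finite order, hence trivially. As \(\A^1_k\) has no non-trivial connected finite \'etale cover, the claim follows.

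Thus every \(\varphi\in G\) is defined over \(k(c)\). Composing \(\varphi\) with the Abel--Jacobi map given by the section, we get a point of \(B\) over the function field of \(Y_\eta\). Since \(c=t-u\) on \(Y_\eta\), this function field is \(k(X\times C_f)\). We obtain a rational map \(X\times C_f\dashrightarrow B\). Such a map is a morphism, and it has the form
\[
(x,p)\mapsto h_1(x)+h_2(p).
\]
The map \(h_1\) is constant, because \(\Hom(\Jac(X),B)=0\). It follows that \(\varphi=\varphi_2\circ\pr_*\) for some \(\varphi_2\in\Hom(J_f,B)\).

Apply Theorem \ref{thm:Noot} to the product of \(B\) with the relative Jacobian over \(U\). We find \(c\in U(k)\) such that every homomorphism \(\Jac(Y_{f,c})\to B\) is the specialization of an element of \(G\), and so factors through \(\pr_*\). Then every morphism \(Y_{f,c}\to B\) factors through \(\pr\).
\end{proof}

\subsection{Lifting along isogenies}

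Let \(\pi\colon B'\to B\) be an isogeny of abelian varieties over \(k\), of degree a power of \(\ell\). We say that \(C_f\) \emph{lifts along} \(\pi\) if every morphism \(C_f\to B\) factors through \(\pi\). A given morphism factors through \(\pi\) if and only if the induced map from the \'etale fundamental group of \(C_f\) to \(\ker\pi\cong T_\ell B/\pi(T_\ell B')\) is zero. Therefore
\begin{equation}\label{eq:lifting}
C_f\text{ lifts along }\pi\quad\Longleftrightarrow\quad\varphi(T_\ell J_f)\subset\pi(T_\ell B')\ \text{ for all }\varphi\in\Hom(J_f,B).
\end{equation}
No bound is imposed here on the degree of \(\varphi\). The condition is nevertheless definable, as long as \(\pi\) varies in an algebraic family.

\begin{proposition}\label{prop:lifting}
Let \(Z\) be an affine \(k\)-variety, and let \(\pi\colon\sA'\to\sA\) be an isogeny of \(\ell\)-power degree between projective abelian schemes over \(Z\). There is a set \(D\subset\sS(k)\times Z(k)\), definable in \(K\), such that for all \((f,z)\) with \(\Hom(\Jac(X),\sA_z)=0\),
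\[
(f,z)\in D\quad\Longleftrightarrow\quad C_f\text{ lifts along }\pi_z.
\]
\end{proposition}

\begin{proof}
Let \(D\) be the set of pairs \((f,z)\) for which there is \(c\in k\), admissible for \(f\), such that
\begin{equation}\label{eq:surjective}
\pi_z\colon\sA'_z(K_{f,c})\to\sA_z(K_{f,c})\quad\text{is surjective.}
\end{equation}

We first check that \(D\) is definable. It is well known that \(k\) is definable in \(K\) (see \cite{Dur86}). Indeed, if the Fermat curve of degree \(N\) has genus larger than that of \(X\), then \(k\) is the set of \(a\in K\) for which \(a^N+b^N=1\) has a solution \(b\in K\). Admissibility is a finite set of polynomial inequations. The field \(K_{f,c}\) is the set \(K^2\), with operations given by polynomials in \(t\), \(c\) and the coefficients of \(f\). Finally, embed \(\sA\) and \(\sA'\) in projective spaces over \(Z\). These schemes and the graph of \(\pi\) are then given by finitely many polynomial equations. Writing points in homogeneous coordinates, we see that \eqref{eq:surjective} is a first-order condition on \((f,z,c)\).

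Suppose that \(\Hom(\Jac(X),\sA_z)=0\) and that \(C_f\) lifts along \(\pi_z\). Choose \(c\) as in Proposition \ref{prop:twist} for \(B=\sA_z\). A point of \(\sA_z(K_{f,c})\) is a morphism \(Y_{f,c}\to\sA_z\). It factors through \(C_f\), hence through \(\pi_z\). Thus \((f,z)\in D\).

Conversely, suppose that \eqref{eq:surjective} holds for an admissible \(c\), and let \(h\colon C_f\to\sA_z\) be a morphism. Then \(h\circ\pr\) factors through \(\pi_z\). So \(\pr\) factors through a connected component \(C'\) of the \'etale cover \(C_f\times_{\sA_z}\sA'_z\) of \(C_f\). The \'etale cover \(Y_{f,c}\times_{C_f}C'\) of \(Y_{f,c}\) then has a section, and it is connected by Lemma \ref{lem:connected}. Hence \(C'\to C_f\) has degree one, and \(h\) factors through \(\pi_z\).
\end{proof}

\subsection{Proof of Theorem \ref{thm:definable}}

We start with the definability of \(\sI\). Since \(A\) is a simple abelian surface, \(f\) lies in \(\sI\) if and only if \(\Hom(J_f,A)\neq0\). By \eqref{eq:lifting}, the curve \(C_f\) lifts along \([2]\colon A\to A\) if and only if every element of \(\Hom(J_f,A)\) is divisible by \(2\). This group is free of finite rank, so this happens exactly when it is zero. In view of \eqref{eq:choiceA}, Proposition \ref{prop:lifting} with \(Z\) a point shows that \(\sI\) is definable.

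We next consider betweenness. Fix a prime \(\ell\). Let \(Z\to\sS\) be the finite \'etale cover whose points are the pairs \(z=(f,H)\), where \(H\subset J_f[\ell]\) is Lagrangian for the Weil pairing. Multiplication by \(\ell\) on \(J_f\) induces an isogeny
\[
\pi_z\colon J_f/H\to J_f,
\]
and these are the fibres of an isogeny of projective abelian schemes over \(Z\). The image of \(T_\ell(J_f/H)\) under \(\pi_z\) is the preimage of \(H\) under the reduction map \(T_\ell J_f\to J_f[\ell]\). Let \(D\) be the definable set given by Proposition \ref{prop:lifting}. Its conclusion applies to \(z=(f,H)\) whenever \(f\in\sI\), by \eqref{eq:choiceA}.

Take \(f,f'\in\sI\), choose an isogeny \(\psi\colon J_f\to A\), and set \(M=\psi(T_\ell J_f)\). Then \(\psi\) identifies \(J_f[\ell]\) with \(M/\ell M\), and the two symplectic forms agree up to a non-zero scalar. The group \(\Hom(J_{f'},J_f)\) is infinite cyclic. A generator \(\varphi\) is not divisible by \(\ell\), so it does not vanish on \(J_{f'}[\ell]\). Thus
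\[
L'=\psi\varphi(T_\ell J_{f'})
\]
is the representative of \(\beta_\ell(f')\) which is primitive in \(M\). By \eqref{eq:lifting},
\[
\big(f',(f,H)\big)\in D\quad\Longleftrightarrow\quad\overline{L'}\subset H.
\]
Lemma \ref{lem:between}(3) now shows that, for \(f,f',f''\in\sI\), one has \(\beta_\ell(f)\in[\beta_\ell(f'),\beta_\ell(f'')]\) if and only if there is no \(z\in Z(k)\) above \(f\) with \((f',z)\in D\) and \((f'',z)\in D\). This condition is definable in \(K\).

It remains to prove surjectivity. Let \(\ell_1,\dots,\ell_r\) be distinct primes, and represent given elements of \(\B_{\ell_1},\dots,\B_{\ell_r}\) by symplectic lattices \(L_i\subset T_{\ell_i}A\). There is an isogeny \(\psi\colon B\to A\) such that \(\psi(T_{\ell_i}B)=L_i\) for every \(i\), and \(\psi(T_qB)=T_qA\) for every other prime \(q\). Set \(m=\prod_i\ell_i^{\nu(L_i)}\). At every prime, the Weil pairing of \(\psi^*\theta\) is \(m\) times a perfect pairing. Hence \(\psi^*\theta\) has kernel \(B[m]\), and it equals \(m\theta'\) for a principal polarization \(\theta'\) of \(B\).

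By a theorem of Weil \cite{Wei57}, a principally polarized abelian surface over \(k\) is either a product of elliptic curves or the Jacobian of a smooth curve of genus two. Since \(B\) is simple, we have \(B\cong J_f\) for some \(f\in\sS(k)\). Then \(f\in\sI\), and \(\beta_{\ell_i}(f)\) is the class of \(L_i\) for every \(i\). This completes the proof of Theorem \ref{thm:definable}, and with it the proof of the Main Theorem.\qed

\end{document}
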